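\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\lh}{\operatorname{lh}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ub}{\operatorname{ub}}
\newcommand{\bal}{\mathbin{\mathrm{bal}}}
\newcommand{\monus}{\mathbin{\dot-}}
\newcommand{\SA}{\mathbf{SA}}
\newcommand{\ALG}{\mathbf{ALG}}
\newcommand{\VTC}{\mathit{VTC}^0}
\newcommand{\BTC}{\mathit{BTC}^0}
\newcommand{\TC}{\mathrm{TC}^0}
\newcommand{\PV}{\mathit{PV}_1}
\newcommand{\IE}{\mathit{IE}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newenvironment{idea}{\par\noindent\textbf{Idea.} }{\par\medskip}

\title{Polynomial time arithmetic from polynomial equations}
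\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article shows that bounded arithmetic can be founded on polynomial equations alone. Let $\IE_n$ be arithmetic in the language $0,1,+,\times,\le$, with induction for formulas having $n$ alternating blocks of bounded quantifiers. Let $\Omega$ be a Diophantine form of the axiom that $x^{\log x}$ exists. We prove that $\IE_n+\Omega$ and Buss's $T^n_2$ are the same theory, for every $n\ge1$. Thus, given $\Omega$, induction on the bounded solvability of Diophantine equations yields all of Cook's polynomial time reasoning, and induction for all NP predicates. It follows that every inclusion $\IE_n\subseteq\IE_{n+1}$ is proper unless the polynomial hierarchy collapses.

The proof eliminates sharply bounded quantifiers inside a system whose only induction is the least number principle for quantifier-free formulas on a logarithmic range. It also gives axiomatizations of $\VTC$, $\PV$ and $T^1_2$ by induction principles for quantifier-free formulas about the ordinary operations of arithmetic.
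\end{abstract}

\tableofcontents

\section{Introduction}

A formal theory of polynomial time should turn proofs into efficient algorithms, and should have a proof to match every efficiently solvable problem. Japaridze's \emph{ptarithmetic} \cite{Jap} meets both demands and adds a third. The reasoning should concern numbers, their sums and their products, rather than coded machines. Japaridze achieves this by keeping Peano arithmetic and changing the underlying logic. The older approach of bounded arithmetic keeps the logic and restricts induction. His objection to it \cite{Jap,Jap26} is the loss of \emph{intensional} strength: a weak theory may have some formula for every efficient algorithm, and yet prove too little about the formulas one cares about.

We ask what is lost if the older approach is made to meet the third demand in the most literal way. Suppose induction is allowed only for statements of the form
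\begin{equation}\label{dio}
\text{``the equation }p(x,\vec y)=q(x,\vec y)\text{ has a solution with }\vec y\le t(x)\text{''},
\end{equation}
where $p,q,t$ are polynomials, possibly with parameters. The resulting theory is the system $\IE_1$ studied by Wilmers \cite{Wil} and Kaye \cite{Kaye}. It is the first level of a hierarchy $\IE_1\subseteq\IE_2\subseteq\ldots$ whose union is $I\Delta_0$.

The connection between arithmetic and complexity has been developed mainly in another hierarchy, Buss's $T^1_2\subseteq T^2_2\subseteq\ldots$ \cite{Buss}. It differs from the first in two respects. It has a function growing like $x^{\log x}$, which any theory of polynomial time needs. It also admits, free of charge, \emph{sharply bounded} quantifiers, which range over the digit positions of a number. These are how machines enter the theory, since they let an induction formula say that every step of a computation is correct. A formula such as (\ref{dio}) has no apparent way to say this. Kaye \cite{Kaye} showed that the difference disappears in the presence of full exponentiation, but exponentiation takes one far outside polynomial time.

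Our main result is that the growth rate is the only difference. For a Diophantine axiom $\Omega$ expressing the existence of $x^{\log x}$,
\[
\IE_n+\Omega\ =\ T^n_2\qquad\text{for every }n\ge1 .
\]
In particular, $\IE_1+\Omega$ contains Buss's $S^1_2$ and the first-order version $\PV$ of Cook's theory of polynomial time \cite{Cook}. Everything that has been formalized in those theories can be proved from $\Omega$ by induction on polynomial equations.

The distinction between extensional and intensional strength matters here. The extensional question is whether Diophantine equations with solutions of polynomial length \emph{define} all NP sets in the standard model. This is the problem of Adleman and Manders \cite{AM}, on which see Section~\ref{credit}. A positive answer does not by itself tell us what $\IE_1+\Omega$ \emph{proves}. To use a Diophantine definition, the theory must verify it, and it must do so before it has sequences, iterated sums, or induction for statements about them. Most of the paper is devoted to a construction that can be verified under these conditions.

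The verification needs much less than $\IE_1+\Omega$. We carry it out in a system $\SA$ (``school arithmetic''). Its operations are addition, subtraction, multiplication, integer division, binary length and suitably bounded powers of $2$. Its only induction is the least number principle for quantifier-free formulas on a logarithmic range. We show that $\SA$ eliminates sharply bounded quantifiers. Three central theories then acquire quantifier-free induction principles:
\begin{center}
\begin{tabular}{ll}
least number principle on a logarithmic range & $\VTC$\\
the same, together with ordinary induction & $\PV$\\
unrestricted least number principle & $T^1_2$
\end{tabular}
\end{center}
The results from the literature on which these theorems depend are collected in Facts~\ref{factA} and~\ref{factB}. The deepest is Je\v r\'abek's theorem that $\VTC$ has iterated products.

\section{An informal overview of the main construction}

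Our induction formulas can mention only a fixed number of integers. We therefore handle a sequence $a(0),\ldots,a(N-1)$ through the single integer $\sum_i a(i)z^i$. If this integer is given by a term in which $z$ is a variable, we call the sequence an \emph{array}. By taking $z$ very large and dividing with remainder, one can shift arrays, sum them, and multiply two of them entry by entry. A quantifier requires more, namely the ability to test $a(i)=0$ for all $i$ at once.

To obtain this, repeat each entry along a block of consecutive positions, and form
\[
F(z)=\sum_l\binom Wl\,a(\text{the block containing }l)\,z^l .
\]
The coefficient of $z^{nq}$ in $F(z)^n$ is a weighted sum of products of $n$ entries. Almost all the weight falls on products whose factors all come from positions near $q$. If $q$ is the middle of block $i$, the coefficient is therefore very close to $\binom{Wn}{nq}a(i)^n$. One exponentiation of an integer has raised all entries to the $n$th power. The binomial factor is removed by a finite version of Wallis's integrals, and the error by rounding. High powers give the test for zero, and with it quantifiers and counting.

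It remains to show that the binary digits of an arbitrary number $x$ form an array. Entrywise powers and Fermat's little theorem give the array of residues of $x$ modulo small primes. Chinese remaindering then recovers the digits.

\section{The systems introduced}\label{systems}

\subsection{Systems in the language of rings}

$\mathit{PA}^-$ is the theory of nonnegative parts of discretely ordered commutative rings, in the language $0,1,+,\times,\le$. A formula is \textbf{open} if it has no quantifiers. An \textbf{$E_n$-formula} consists of $n$ alternating blocks of bounded quantifiers, the first existential, followed by an open formula. $\IE_n$ is $\mathit{PA}^-$ with induction for $E_n$-formulas. Parameters are allowed in all schemes. By introducing slack variables, and taking products and sums of squares of equations, every $E_1$-formula can be put in the form (\ref{dio}).

For $a\ge2$, a \textbf{Pell pair} for $a$ is a pair $(u,v)$ with
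\[
u<v,\qquad u^2+v^2=(a+2)uv+1 .
\]
Its \textbf{index} is $u\bmod a$, and its \textbf{value} is $(v-au)\bmod(2a-1)$. In the standard model the $k$th Pell pair, counting from $(0,1)$, has index $k\bmod a$, value $2^k\bmod(2a-1)$, and size roughly $a^k$. Our growth axiom is
\[
\Omega:\qquad\text{for every }a\ge2\text{ there is a Pell pair for $a$ whose value is at least }a .
\]
Over $I\Delta_0$ it is equivalent to the usual axiom $\Omega_1$ (Corollary~\ref{cor1}). We use this form because the usual one refers to a definition of exponentiation whose properties are not available in $\IE_1$. Kaye \cite{Kaye} treats full exponentiation in the same way.

\subsection{Systems with division}

The language $\mathcal L$ has, in addition, the symbols $x\monus y$, $\lfloor x/y\rfloor$, $\lh x$, $e(x,y)$ and $x\#y$. Here $\lh x$ is the binary length of $x$, with $\lh0=0$, while $e(x,y)=2^{\min(x,\lh y)}$ and $x\#y=2^{\lh x\cdot\lh y}$. We reserve $|x|$ for absolute value. The theory $\ALG$ has no induction. It consists of $\mathit{PA}^-$ and the following axioms.
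\begin{enumerate}
\item $x\monus y=0$ if $x\le y$, and $(x\monus y)+y=x$ otherwise.
\item $\lfloor x/0\rfloor=0$, and $y\lfloor x/y\rfloor\le x<y\lfloor x/y\rfloor+y$ if $y>0$.
\item $e(0,y)=1$; \ $e(x+1,y)=2e(x,y)$ if $x<\lh y$; \ $e(x,y)=e(\lh y,y)$ if $x\ge\lh y$; \ $e(x,y)=e(x,z)$ if $x\le\lh y\le\lh z$.
\item $\lh0=0$, and $y<e(\lh y,y)\le2y$ if $y>0$.
\item $\lh x\cdot\lh y\le\lh(x\#y)$ and $x\#y=e(\lh x\cdot\lh y,\ x\#y)$.
\end{enumerate}
The system $\SA$ is $\ALG$ with \textbf{short minimization} for open $\mathcal L$-formulas $\varphi$:
\[
i\le\lh y\wedge\varphi(i)\ \to\ \exists j\le i\,\bigl(\varphi(j)\wedge\forall k<j\,\neg\varphi(k)\bigr).
\]
A formula is \textbf{sharply bounded} if all its quantifiers have bounds of the form $\lh t$. The $E_n(\mathcal L)$-formulas are defined like the $E_n$-formulas, with $\mathcal L$-terms allowed. \textbf{Length induction} is induction with the conclusion weakened to $\forall y\,\varphi(\lh y)$.

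\subsection{What is taken from the literature}

The theory $\VTC$ \cite{CN} has two sorts, numbers and bounded sets of numbers. Its language has the ring symbols on numbers, membership, and the least strict upper bound $\ub X$ of a set. A \textbf{$\Sigma^B_0$-formula} has bounded number quantifiers and no set quantifiers. The axioms are a fragment of $\mathit{PA}^-$, extensionality, the definition of $\ub$, bounded $\Sigma^B_0$-comprehension, and the counting axiom. The last says that, for all $X$ and $n$, some set codes a sequence with $c_0=0$ and $c_{i+1}=c_i+[i\in X]$ for $i<n$. Here and below $[\theta]$ is $1$ if $\theta$ holds and $0$ otherwise.

A \textbf{counting formula} is built like a $\Sigma^B_0$-formula, but may also say that the number of $j<t$ satisfying a previously built formula equals $t'$. By \textbf{$\TC$ functions} we mean the function symbols of the standard universal extension of $\VTC$ by definitions. A set $X$ is also read as the binary numeral of $\sum_{j\in X}2^j$.

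\begin{fact}\label{factA}
The following hold provably in $\VTC$.
\begin{enumerate}
\item[(a)] The $\TC$ functions have polynomially bounded size. They are closed under composition, bounded comprehension and bounded minimization over numbers. Every formula built from them with bounded number quantifiers is equivalent to a counting formula and satisfies comprehension and minimization {\rm\cite[Ch.~IX]{CN}}.
\item[(b)] Binary numerals satisfy $\mathit{PA}^-$. Their ring operations, their iterated sums, and the natural embedding of numbers into numerals are $\TC$ functions satisfying the expected recursions {\rm\cite[Ch.~IX]{CN}, \cite[\S2]{Jer22}}.
\item[(c)] Iterated products of numerals, and division with remainder, are $\TC$ functions satisfying their defining conditions {\rm\cite{Jer22}}.
\end{enumerate}
\end{fact}

Let $\BTC$ be the one-sorted form of $\VTC$, that is, the theory of its binary numerals with a symbol for each $\TC$ function. We call two theories \textbf{the same}, and write $=$ between them, if they have a common extension by definitions.

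\begin{fact}[{see \cite[\S\S2--4]{Jer20} and \cite{Jer06,Pol}}]\label{factB}
$\PV$ is $\BTC$ with induction for sharply bounded formulas. For $n\ge1$, consider the formulas consisting of $n$ alternating blocks of bounded quantifiers, the first existential, followed by a sharply bounded formula. Then $T^n_2$ is $\BTC$ with induction for these formulas, and $S^n_2$ is $\BTC$ with length induction for them.
\end{fact}

\subsection{The main results}

\begin{theorem}\label{main}
For every $n\ge1$, \ $\IE_n+\Omega=T^n_2$.
\end{theorem}

\begin{theorem}\label{qe}
$\SA=\BTC$, and every function symbol of $\BTC$ is provably equal to an $\mathcal L$-term. In particular, every sharply bounded formula is equivalent in $\SA$ to an open $\mathcal L$-formula.
\end{theorem}

\begin{theorem}\label{table}
\begin{enumerate}
\item[(a)] $\SA$ with induction for open formulas is $\PV$.
\item[(b)] For $n\ge1$, $\ALG$ with induction for $E_n(\mathcal L)$-formulas is $T^n_2$. With length induction instead, it is $S^n_2$.
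\item[(c)] $\ALG$ with the least number principle for open formulas is $T^1_2$.
\end{enumerate}
\end{theorem}

Theorem~\ref{qe} will be proved in Sections~\ref{sums}--\ref{digits}, Theorem~\ref{table} in Section~\ref{division}, and Theorem~\ref{main} in Section~\ref{pell}.

\section{Explicit functions and sums}\label{sums}

\begin{convention}
Until the end of Section~\ref{digits} we work in an arbitrary model $M$ of $\SA$. ``Integer'' and ``rational'' refer to the ordered ring of $M$ and its fraction field. Every term that we construct depends only on the terms from which it is constructed, and not on $M$. The number $d$ of indices is always standard.
\end{convention}

An element of $M$ is \textbf{short} if it is at most $\lh y$ for some $y$. The short elements form an initial segment $L$, on which $2^i=e(i,y)$ is well defined. By the axioms, $L$ contains $2$ and is closed under multiplication, hence under addition. Short minimization gives $2^{i+j}=2^i2^j$ and $i<2^i$. Thus $2^i$ is increasing, and $\lh y$ is the least $i$ with $y<2^i$.

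\begin{definition}
Let $f(\vec x,\vec i\,)$ be an integer-valued function of integers $\vec x$ and short elements $\vec i$. It is \textbf{explicit} if it is the difference of two $\mathcal L$-terms in the positive and negative parts of $\vec x$ and the numbers $2^{i_1},2^{i_2},\ldots$\,. A rational-valued function is explicit if it is a quotient of two such functions. An explicit integer-valued function is \textbf{small} if its absolute value is bounded by the length of an explicit function.
\end{definition}

Explicit functions are closed under composition and under definition by open cases. Lengths and short arguments are small, and so are sums and products of small functions. A nonnegative small function may be substituted for a short argument, by means of $e$. For $m>0$, the \textbf{balanced remainder} $x\bal m$ is the $r\equiv x\pmod m$ with $-m/2<r\le m/2$. It is explicit.

For short $N\ge1$, \textbf{box $N$} is the set of tuples $\vec i=(i_1,\ldots,i_d)$ with all entries below $N$. Such tuples are coded by the numbers below $N^d$ and decoded by division. So, if an open statement about explicit functions fails somewhere in a box, it has a lexicographically least failure there. We call arguments by this principle \textbf{short induction}. No other induction is available in $M$.

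\begin{lemma}\label{power}
\begin{enumerate}
\item[(a)] An explicit integer-valued function $a(\vec i\,)$ is bounded on box $N$ by an explicit function of $N$ and its other arguments.
\item[(b)] There is an explicit function $x^n$, for integer $x$ and short $n$, with $x^0=1$ and $x^{n+1}=x\cdot x^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every term is majorized by a monotone term, because $x\monus y$, $\lfloor x/y\rfloor$ and $\lh x$ are at most $x$, and $e(x,y)\le2y+1$.

(b) Put $l=\lh|x|$, $h=l(n+1)+2$ and $m=2^h-x$, so that $m>2\cdot2^{ln}$. Let $r_j=2^{hj}\bal m$. Then $r_0=1$ and $r_{j+1}\equiv xr_j\pmod m$. Short induction gives $|r_j|\le2^{lj}$ for $j\le n$, and $r_{j+1}=xr_j$ for $j<n$. By another short induction this recursion determines $r_j$ independently of $n\ge j$. Set $x^n=r_n$.
\end{proof}

The laws of exponents, the compatibility of powers with order and congruences, and Bernoulli's inequality follow by short induction. We use the last in the form $(m/(m+1))^m\le1/2$ for short $m\ge1$.

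\begin{definition}
Let $a(\vec i\,)$ be explicit. We call $\vec i$ its \textbf{indices}, and its remaining, suppressed arguments its \textbf{parameters}. Let $\Delta_t$ be the forward difference in the $t$th index. An explicit $s$ is a \textbf{sum of $a$ up to $N$} if $s(\vec n)=0$ whenever some $n_t$ is $0$, and $\Delta_1\cdots\Delta_ds=a$ on box $N$. For $\vec n\le N$ we then write $s(\vec n)=\sum_{\vec i<\vec n}a(\vec i\,)$. The function $a$ is \textbf{summable} if one explicit $s$, with $N$ as a further parameter, is such a sum for all $N$.
\end{definition}

The function $\Delta_{t+1}\cdots\Delta_ds$ is a sum of $a$ over the first $t$ indices. So $d$ short inductions, one for each index, show that sums are unique and preserve inequalities and congruences. They are linear, and may be shifted or split. Vanishing summands may be dropped. The order of summation is irrelevant, since differences commute. We use these rules freely, but \emph{we never form a sum that has not been shown to exist}. In proving summability we may fix $N$ and use auxiliary quantities that are explicit in $N$ and the parameters.

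\begin{lemma}[Reduction]\label{red}
Let $a,b$ be explicit and integer-valued, and let $s$ be a sum of $a$ up to $N$. Suppose that $a\equiv b\pmod m$ and $|b|\le B$ on box $N$, where $2N^dB<m$. Then $s\bal m$ is a sum of $b$ up to $N$.
\end{lemma}

\begin{proof}
Put $u_t=(\Delta_{t+1}\cdots\Delta_ds)\bal m$, so that $u_0=b$. Suppose $|u_{t-1}|\le N^{t-1}B$. Displaying only the $t$th argument, we have $u_t(0)=0$ and $u_t(k+1)\equiv u_t(k)+u_{t-1}(k)\pmod m$. Short induction on $k\le N$ gives $|u_t(k)|\le kN^{t-1}B<m/2$, and shows that the congruence is an equality. Hence $\Delta_tu_t=u_{t-1}$ for $t=1,\ldots,d$.
\end{proof}

\section{Some closure properties of arrays}

\begin{definition}
An explicit integer-valued function $a(\vec i\,)$ is an \textbf{array} if $a(\vec i\,)z_1^{i_1}\cdots z_d^{i_d}$ is summable, where $\vec z$ are new integer parameters. Arrays are read as $0$ at negative arguments. An \textbf{affine form} is an expression $c_0+c_1i_1+\cdots+c_di_d$ whose coefficients are small functions of the parameters.
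\end{definition}

\subsection{Products and substitutions}

\begin{lemma}\label{clos}
Let $a,b$ be arrays and $\ell,\ell_1,\ldots,\ell_d$ affine forms. The following are arrays.
\begin{enumerate}
\item[(a)] Any explicit integer-valued function of the parameters; $w^i$ for a parameter $w$; $a+b$; $a(\vec i\,)b(\vec j\,)$ for disjoint lists of indices; $a$ with an index turned into a parameter; and $\sum_{j<n}a(\vec i,j)$ for a short parameter $n$.
\item[(b)] $a\cdot[\ell=0]$.
\item[(c)] $a(\ell_1,\ldots,\ell_d)$; \ $[\ell\ge0]$; \ the entrywise product $ab$; \ $\sum_{j<\ell(\vec i\,)}a(\vec i,j)$; and the function $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The geometric sum is explicit: it is $(z^n-1)/(z-1)$, or $n$ if $z=1$. This gives the first two items. For the next two, add or multiply the given sums. For the last two, set the relevant $z$ to $1$, and take a difference or fix the upper limit.

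(b) Fix $N$. Let $c(\vec i\,)=a(\vec i\,)z_1^{i_1}\cdots z_d^{i_d}$. Choose an explicit $B\ge|c|$ and a small $K>|\ell|$ on box $N$. Obtain $\ell^+$ from $\ell$ by reducing its coefficients modulo $K$ into $[0,K)$. Put $U=2N^dB+2$. Multiplying each $z_t$ by a suitable power of $U$ shows that $cU^{\ell^+}$ has a sum. Lemma~\ref{red}, with modulus $U^K-1>2N^dBU^{K-1}$, gives a sum of $cU^{\ell^+\bmod K}$. A second application, with modulus $U$, gives a sum of $c\cdot[\ell^+\bmod K=0]$. On the box this function is $c\cdot[\ell=0]$.

(c) On a given box, $a(\ell_1(\vec j\,),\ldots,\ell_d(\vec j\,))$ equals $\sum_{\vec i<n}a(\vec i\,)\prod_t[i_t=\ell_t(\vec j\,)]$ for a sufficiently large small $n$. Taking $a=1$ gives $[\ell\ge0]$. Substituting $\vec i$ for $\vec j$ in $a(\vec i\,)b(\vec j\,)$ gives $ab$. The sum with a variable limit is $\sum_{j<n}a\cdot[j<\ell]$ for large small $n$. Finally, $i=\sum_{j<i}1$.
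\end{proof}

An explicit rational-valued function is a \textbf{rational array} if, on box $N$, it equals $A/D$, where $A$ is an array with parameter $N$, and $D>0$ is an integer explicit in $N$ and the parameters. Lemma~\ref{clos} extends to rational arrays by clearing denominators. For powers of a fraction, use $(u/v)^i=u^iv^{N-i}/v^N$. From now on we apply the lemma without mention.

\begin{lemma}[Rounding]\label{round}
Let $b$ be explicit and integer-valued. Suppose some rational array, with further short parameters $N$ and $h$, is within $2^{-h}$ of $b$ on box $N$. Then $b$ is an array.
\end{lemma}

\begin{proof}
Fix $N$ and $\vec z$. Write $\zeta=z_1^{i_1}\cdots z_d^{i_d}$, and let $B$ bound $|\zeta|$ on the box. Choose a small $h$ with $2^h>2N^dB$, and let $A/D$ be the approximation. Then $A\zeta\equiv(A-Db)\zeta\pmod D$, and $|(A-Db)\zeta|\le2^{-h}DB$. By Lemma~\ref{red}, $(A-Db)\zeta$ has a sum. Subtract it from the sum of $A\zeta$ and divide by $D$.
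\end{proof}

\subsection{Powers of polynomials}

The \textbf{convolution} of two rational arrays is the rational array $(f*g)(k)=\sum_{l\le k}f(l)g(k-l)$. It is commutative and associative, as one sees by writing it as $\sum_{l,l'}f(l)g(l')[l+l'=k]$ and changing the order of summation.

\begin{lemma}\label{conv}
Let $f(l)$ be a rational array that vanishes for $l>n$, where $n$ is a small function of the parameters. There is a rational array $f^{(m)}(k)$, in the indices $m,k$, with $f^{(0)}(k)=[k=0]$ and $f^{(m+1)}=f*f^{(m)}$. If $f$ is an array, so is $f^{(m)}(k)$.
\end{lemma}

\begin{idea}
The coefficients of $F^m$ are the digits of the integer $F(U)^m$ in a large base $U$. That no carry occurs at a given position is an open statement.
\end{idea}

\begin{proof}
Clearing a denominator, we may assume that $f$ is an array. Choose $B\ge1$ with $(n+1)|f(l)|\le B$ for all $l$. Fix $N$ and $U>2B^N$. Put $F=\sum_{l\le n}f(l)U^l$. Let $r(m,k)=F^m\bal U^k$ for $k\ge1$, and $r(m,k)=0$ for $k\le0$. We claim that
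\begin{equation}\label{nocarry}
|r(m,k)|\le B^mU^{k-1}\qquad(m\le N,\ k\ge1).
\end{equation}
Use short induction on $(m,k)$. The case $m=0$ is clear. We have $F^{m+1}=\sum_{l\le n}f(l)U^lF^m$. Modulo $U^k$, the $l$th summand is congruent to $f(l)U^lr(m,k-l)$, whose absolute value is at most $|f(l)|B^mU^{k-1}$. Lemma~\ref{red} gives
\[
r(m+1,k)=\sum_{l\le n}f(l)U^lr(m,k-l),
\]
and (\ref{nocarry}) follows.

Define the integer $f^{(m)}(k)=\bigl(r(m,k+1)-r(m,k)\bigr)/U^k$. Subtracting two instances of the last display gives the required recursion. By short induction, the recursion shows that $f^{(m)}(k)$ does not depend on $U$ or $N$, and that $|f^{(m)}(k)|\le B^m$.

Given $y,z$, put $C=\bigl((|y|+1)(|z|+1)B\bigr)^N$ and take $U>2N^2C+|z|$. For $t\le N$, reduce the geometric sum of $y^mF^m$ modulo $U^t$. By (\ref{nocarry}) and Lemma~\ref{red}, this gives $\sum_{m<n'}y^mr(m,t)$ explicitly. As a function of $(n',t)$, that is a sum of $y^mU^kf^{(m)}(k)$. Reducing it modulo $U-z$ gives a sum of $y^mz^kf^{(m)}(k)$.
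\end{proof}

Taking $f(l)=[l\le1]$ defines the array $\binom mk$, and the recursion becomes Pascal's rule. Short induction on $(m,k)$ then gives positivity for $0\le k\le m$, vanishing elsewhere, symmetry, Vandermonde's convolution, and
\begin{equation}\label{ratios}
(k+1)\binom m{k+1}=(m-k)\binom mk,\qquad
(k+1)\binom{m+1}{k+1}=(m+1)\binom mk=(m+1-k)\binom{m+1}k .
\end{equation}
Short induction on $m$ gives the binomial theorem.

\section{The summability of entrywise powers}

\subsection{Dividing by a binomial coefficient}

\begin{lemma}\label{recip}
There is a rational array $\rho(J)$, with short parameters $T$ and $H\ge1$, such that
\[
1\le\binom TJ\rho(J)\le\bigl(1+4TH2^{-H}\bigr)^2\qquad\text{for }H\le J\le T-H .
\]
\end{lemma}

\begin{idea}
Let $\gamma(j)=\binom{2j}j4^{-j}$. An alternating sum gives $\gamma(j)\gamma(r)/\binom{j+r}j$, so it is enough to divide by $\gamma$. Now $\gamma(j)$ is, up to a constant, an even Wallis integral, and $1/(j\gamma(j))$ is an odd one. The odd integral has a series in terms of even ones, which converges rapidly for large $j$. The proof uses only the recursions behind these remarks.
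\end{idea}

\begin{proof}
By (\ref{ratios}), $\gamma(j+1)=\gamma(j)(2j+1)/(2j+2)$. Hence $0<\gamma(j)\le1$. The explicit function $s(j,r)=\gamma(j)\gamma(r)/\binom{j+r}j$ satisfies
\begin{equation}\label{srec}
s(j+1,r)=\frac{2j+1}{2(j+r+1)}\,s(j,r),\qquad s(j,r+1)=\frac{2r+1}{2(j+r+1)}\,s(j,r).
\end{equation}
Thus $s(j,0)=\gamma(j)$ and $s(j,r+1)=s(j,r)-s(j+1,r)$. By Pascal's rule, the rational array
\[
\sum_{k\le r}(-1)^k\binom rk\gamma(j+k)
\]
satisfies the same two equations. It equals $s(j,r)$, by short induction on $(r,j)$ with $j+r$ bounded. So $s$ is a rational array.

Put $\sigma(j)=\sum_{r<H}\gamma(r)s(j,r)$. We claim that
\begin{equation}\label{tele}
(2j+1)\sigma(j+1)-2j\sigma(j)=2H\gamma(H)s(j,H).
\end{equation}
Both sides are $0$ for $H=0$. When $H$ increases by one, the two sides increase by $\gamma(H)s(j,H)$ times, respectively,
\[
\frac{(2j+1)^2}{2(j+H+1)}-2j\qquad\text{and}\qquad\frac{(2H+1)^2}{2(j+H+1)}-2H .
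\]
These are equal, so (\ref{tele}) follows by short induction.

Let $\mu(j)=j\gamma(j)\sigma(j)$. Then (\ref{tele}) gives
\[
\mu(j+1)-\mu(j)=H\gamma(j)\gamma(H)s(j,H)\ge0 .
\]
In particular $\mu(H)\ge\mu(1)\ge\gamma(1)^2=1/4$. By (\ref{srec}), $s(j,r+1)\le s(j,r)/2$ for $r\le j$. So $s(j,H)\le2^{-H}$ for $j\ge H$, and therefore
\[
1\le\mu(j)/\mu(H)\le1+4TH2^{-H}\qquad(H\le j\le T).
\]
Finally, set
\[
\rho(J)=\frac{s(J,T-J)\cdot J\sigma(J)\cdot(T-J)\sigma(T-J)}{\mu(H)^2}.
\]
This is a rational array, and $\binom TJ\rho(J)=\mu(J)\mu(T-J)/\mu(H)^2$.
\end{proof}

\subsection{Raising all entries to a power}

\begin{theorem}\label{had}
If $a(\vec i\,)$ is an array, then $a(\vec i\,)^m$ is an array in the indices $\vec i,m$.
\end{theorem}

\begin{proof}
On box $N$, several indices can be replaced by the single index $i=i_1+Ni_2+\cdots+N^{d-1}i_d$. Lemma~\ref{clos} performs the passage in both directions. So assume there is one index $i$.

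Fix a box $n\ge2$ for $(i,m)$, and a short $h$. Choose $B\ge1$ bounding $|a|$ on the box, and put $c(i)=a(i)/B$. We construct a rational array within $2^{-h}$ of $c(i)^m$ on the box. This is enough: replace $h$ by $h+n\lh B$, multiply by $B^m$, and apply Lemma~\ref{round}.

Set
\[
H=16(n+h),\qquad K=4nH,\qquad W=4Kn,\qquad T=Wn .
\]
Block $i$ consists of the $l$ with $4Ki\le l<4K(i+1)$. Its middle is $q_i=4Ki+2K$. Define the rational arrays
\[
G_t(k)=\binom{Wt}k,\qquad f(l)=\binom Wl\sum_{i<n}c(i)\,[\,l\text{ is in block }i\,],\qquad\varphi_m=f^{(m)}*G_{n-m}.
\]
Vandermonde's convolution says that $G_t*G_{t'}=G_{t+t'}$. Since $|f|\le G_1$, short induction on $(m,k)$ gives $|f^{(m)}(k)|\le G_m(k)$.

Fix $i<n$, and write $c=c(i)$, $q=q_i$ and $J=nq$. For $m<n$,
\[
\varphi_{m+1}-c\varphi_m=(f-cG_1)*\bigl(f^{(m)}*G_{n-m-1}\bigr).
\]
The first factor vanishes on block $i$ and has absolute value at most $2G_1$ elsewhere. The second has absolute value at most $G_{n-1}$. Hence
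\begin{equation}\label{step}
|\varphi_{m+1}(J)-c\varphi_m(J)|\le2\sum_{\substack{l\le W\\ l\notin\text{block }i}}\tau(l),\qquad\text{where }\tau(l)=\binom Wl\binom{W(n-1)}{J-l}.
\end{equation}

\textbf{Claim.} If $|l-q|\ge2K$, then $\tau(l)\le2^{-H}\binom TJ$.

Let $l\ge q$ and $\tau(l+1)\ne0$. Then $0<J-l\le(n-1)q$. By (\ref{ratios}),
\[
\frac{\tau(l+1)}{\tau(l)}=\frac{W-l}{l+1}\cdot\frac{J-l}{W(n-1)-(J-l)+1}\le\frac{W-q}{l+1}\cdot\frac{(n-1)q}{(n-1)(W-q)}=\frac q{l+1}.
\]
Thus $\tau$ is nonincreasing from $q$ on. From $q+K$ on, each step multiplies it by at most $q/(q+K)\le4n/(4n+1)$. For $l\ge q+2K$, short induction and Bernoulli's inequality now give
\[
\tau(l)\le\Bigl(\frac{4n}{4n+1}\Bigr)^K\tau(q)\le2^{-H}\tau(q).
\]
Also $\tau(q)\le\binom TJ$, by Vandermonde's convolution. By the symmetry of binomial coefficients, the case $l\le q-2K$ is the same case with $W-l$ and $W-q$ in place of $l$ and $q$. This proves the claim.

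We have $\varphi_0(J)=\binom TJ$ and $|c|\le1$. So (\ref{step}), the claim and short induction on $m$ give
\[
\Bigl|\varphi_m(J)-c^m\binom TJ\Bigr|\le2n(W+1)2^{-H}\binom TJ .
\]
Let $x=n+h\ge2$ and $\delta=2^{-4x}$. Both $2n(W+1)$ and $4TH$ are at most $2^{14}x^5\le2^{12x}=\delta2^H$. Moreover $H\le J\le T-H$. With $\rho$ from Lemma~\ref{recip}, we conclude that
\[
|\varphi_m(nq_i)\rho(nq_i)-c(i)^m|\le\delta(1+\delta)^2+\bigl((1+\delta)^2-1\bigr)\le7\delta\le2^{-h}.
\]
Since $nq_i$ is an affine form in $i$, the function $\varphi_m(nq_i)\rho(nq_i)$ is a rational array in $(i,m)$.
\end{proof}

\begin{corollary}\label{zero}
If $a$ is a small array, then $[a=0]$ is an array.
\end{corollary}

\begin{proof}
On a given box, $|a|\le n$ for some small $n\ge1$. By Theorem~\ref{had}, $(1-a^2/n^2)^{n^2h}$ is a rational array. It equals $1$ where $a=0$, and lies in $[0,2^{-h}]$ elsewhere. Apply Lemma~\ref{round}.
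\end{proof}

\section{Arrays as sets}

An \textbf{explicit set} is a set $\{j<n:\chi(j)=1\}$, where $\chi$ is an array with values in $\{0,1\}$ and $n$ is a small function of the parameters. Let $\mathcal S$ be the family of all explicit sets, for all values of the parameters. By short induction each nonempty one has a largest element, so $\ub$ is defined on $\mathcal S$. Put $\mathfrak M=(L,\mathcal S)$.

\begin{lemma}\label{model}
$\mathfrak M$ is a model of $\VTC$. If $\theta(\vec i,\vec X)$ is a counting formula and $\vec X$ are explicit sets, then $[\theta]$ is an array in $\vec i$.
\end{lemma}

\begin{proof}
Let $t,t'$ be nonnegative small arrays. Fix a box, and let $n$ be small and larger than their values on it. Then $[t=t']$ is an array by Corollary~\ref{zero}. So are
\[
[t\le t']=\sum_{j<n}[t+j=t']\qquad\text{and}\qquad[t\in X]=\sum_{j<n}[j\in X]\,[j=t].
\]
Connectives are handled by products and by subtraction from $1$. If $[\theta(\vec i,j)]$ is an array, then
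\[
c(\vec i\,)=\sum_{j<n}[j<t]\,[\theta(\vec i,j)]
\]
is a small array, and $[\exists j<t\ \theta]=1-[c=0]$. For an explicit set $X$ with bound $n$, the number $\ub X$ equals $\sum_{j<n}[\exists k<n\,(j\le k\wedge k\in X)]$, so it is a small function of the parameters. Hence all number terms are small arrays. Induction on formulas now proves the second assertion for $\Sigma^B_0$-formulas, even if small arrays are admitted as further terms.

This gives comprehension. It also gives the counting axiom, because $c_i=\sum_{j<i}[j\in X]$ is a small array, so that the set coding $c_0,\ldots,c_n$ is explicit. The other axioms are immediate. Finally, the counting function of $\mathfrak M$ agrees with the sum $c(\vec i\,)$ above, since both satisfy the same recursion. So the induction on formulas extends to counting formulas.
\end{proof}

For $X\in\mathcal S$, put
\[
\ev X=\sum_{j<\ub X}[j\in X]\,2^j\ \in M .
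\]

\begin{lemma}\label{embed}
\begin{enumerate}
\item[(a)] If $F$ is a set-valued $\TC$ function and $\vec X$ are explicit sets, then $\ev F(\vec i,\vec X)$ is an array in $\vec i$. In particular, it is explicit in $\vec i$ and the parameters of $\vec X$.
\item[(b)] The map $\ev$ embeds the ordered semiring of binary numerals of $\mathfrak M$ into $M$. It sends the numeral of $i\in L$ to $i$, and $\{i\}$ to $2^i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Fact~\ref{factA}(a) and Lemma~\ref{model}, $[j\in F(\vec i,\vec X)]$ is an array in $\vec i,j$. On each box for $\vec i$, it vanishes beyond a small bound on $j$. Multiply by $2^j$ and sum over $j$.

(b) Clearly $\ev\emptyset=0$ and $\ev\{i\}=2^i$. Shifting the sum gives $\ev(2X+b)=2\ev X+b$ for $b\in\{0,1\}$. Write $X_k=\lfloor X/2^k\rfloor$ and $x_k=[k\in X]$, and similarly for $Y$. By (a), the statement
\[
\ev(X_k+Y_k+c)=\ev X_k+\ev Y_k+c\qquad\text{for both }c\in\{0,1\}
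\]
is open in $k$. It holds when $X_k=Y_k=0$. It passes from $k+1$ to $k$, because $X_k+Y_k+c=2(X_{k+1}+Y_{k+1}+c')+b$ when $x_k+y_k+c=2c'+b$. So $\ev$ is additive, by downward short induction. Likewise $\ev(X_kY)=\ev X_k\cdot\ev Y$, using $X_kY=2X_{k+1}Y+x_kY$. The order is preserved because $\ev X>0$ for $X\ne\emptyset$. The statement about the numeral of $i$ follows by short induction on $i$.
\end{proof}

It follows that $\ev$ preserves quotients and remainders and, by short induction, powers and iterated sums.

\section{The summability of binary digits}\label{digits}

We now show that $\ev$ is onto, with an inverse given by a term.

\subsection{Short primes}

Since $\mathfrak M$ is a model of $\VTC$, $L$ is a model of $I\Delta_0$. So nonzero residues modulo a short prime $p$ are invertible. Every integer of $M$ is congruent to such a residue or to $0$. Hence, if $p$ divides a product of two integers, it divides one of them. By (\ref{ratios}), $p$ then divides $\binom pl$ for $0<l<p$. Thus $(y+1)^p\equiv y^p+1\pmod p$, and short induction on $y<p$ gives $y^p\equiv y$. We obtain Fermat's little theorem: $y^{p-1}\equiv1\pmod p$ for every integer $y$ not divisible by $p$.

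Let $P_j\in M$ be the image under $\ev$ of the product of the primes below $j$. By Fact~\ref{factA}(c) and Lemma~\ref{embed}, $P_j$ is explicit and satisfies the obvious recursion. By short induction, a prime $p$ does not divide $P_j$ if $j\le p$, and divides it exactly once if $j>p$.

\begin{lemma}\label{primes}
If $n$ is short and $N=2n(n+3)+2$, then $P_N\ge2^n$.
\end{lemma}

\begin{proof}
Every $m$ with $0<m<N$ divides $P_N^{\lh m}$. This follows by short induction on $m$, removing the least prime factor. Since $N\le2^{n+3}$, all such $m$ divide $\Lambda=P_N^{n+3}$. By (\ref{ratios}),
\[
\frac1{(m+2)\binom{m+1}{k+1}}=\frac1{(m+1)\binom mk}-\frac1{(m+2)\binom{m+1}k}.
\]
Short induction on $(k,m)$ now shows that $(m+1)\binom mk$ divides $\Lambda$ whenever $k\le m\le N-2$. For $t=n(n+3)$ we get $\Lambda\ge\binom{2t}t\ge2^t$, as required.
\end{proof}

\subsection{Residues}

\begin{lemma}\label{res}
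The function $r(j)=[j\text{ is prime}]\cdot(x\bmod j)$ is an array in $j$, with parameter $x$.
\end{lemma}

\begin{idea}
A polynomial in $x$ is congruent to $r(j)$ modulo a high power of $j$. The Reduction Lemma requires one modulus for all $j$. We obtain one by multiplying by weights that are almost equal, and then remove the weights by a second reduction.
\end{idea}

\begin{proof}
Fix $z$ and a box $N\ge3$. Put $Z=|z|+1$, choose a small $h$ with $2^h>4N^2Z^N$, and let $k=2h$. By Theorem~\ref{had}, applied twice, and Lemma~\ref{model},
\[
a(j)=[j\text{ is prime}]\sum_{u<j}u\,\bigl(1-(x-u)^{k(j-1)}\bigr)^k
\]
is an array. Let $j$ be prime. If $x\equiv u\pmod j$, the $k$th power in the summand is $1$ modulo $j^k$. Otherwise it is $0$ modulo $j^k$, by Fermat's little theorem. Hence $a(j)\equiv r(j)\pmod{j^k}$.

Put $\Pi=P_N^k$ and $V=\lfloor\Pi/2^h\rfloor$, so that $V\ge2^{-h-1}\Pi$. For prime $j<N$, let
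\[
Q_j=\Pi/j^k,\qquad W_j=Q_j\lfloor V/Q_j\rfloor,
\]
and let $W_j=0$ for all other $j$. These numbers are images under $\ev$ of $\TC$ functions of $N,h,j$. So $W_j$ is an array, by Lemma~\ref{embed}. For prime $j<N$ we have
\[
0\le V-W_j<Q_j\le4^{-h}\Pi\le2^{1-h}V .
\]
On the box, $a(j)W_jz^j\equiv r(j)W_jz^j\pmod\Pi$, and the right side has absolute value at most $NZ^N2^{-h}\Pi$. By Lemma~\ref{red}, $r(j)W_jz^j$ has a sum. Next, $r(j)W_jz^j\equiv r(j)(W_j-V)z^j\pmod V$, and the right side has absolute value at most $NZ^N2^{1-h}V$. So it too has a sum. The difference of these two sums, divided by $V$, is a sum of $r(j)z^j$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{qe}}

\begin{lemma}\label{onto}
There is an explicit set $X_x$, with the single parameter $x$, such that $\ev X_x=x$ for all $x\in M$.
\end{lemma}

\begin{proof}
Let $n=\lh x$, take $N$ from Lemma~\ref{primes}, and put $P=P_N$. Then $x<P$. By Lemma~\ref{res} and the proof of Lemma~\ref{model}, the sequence $r(0),\ldots,r(N-1)$ is coded by an explicit set with parameter $x$. For prime $p<N$, let $u_p<p$ be the inverse of $P/p$ modulo $p$. In $\mathfrak M$, compute the numeral
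\[
X_x=\Bigl(\sum_{p<N\text{ prime}}r(p)\,u_p\,(P/p)\Bigr)\bmod P .
\]
By Fact~\ref{factA} it is a $\TC$ function of $N$ and the coded sequence. So it is an explicit set with parameter $x$.

Let $y=\ev X_x$. By Lemma~\ref{embed}, $0\le y<P$ and $y\equiv r(p)\equiv x\pmod p$ for each prime $p<N$. Short induction on $j\le N$ shows that $P_j$ divides $x-y$. Indeed, if $j$ is prime and $x-y=P_jw$, then $j$ does not divide $P_j$, so it divides $w$. As $|x-y|<P$, we have $x=y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{qe}]
By Lemmas~\ref{embed} and~\ref{onto}, $\ev$ is an isomorphism of ordered semirings from the binary numerals of $\mathfrak M$ onto $M$. It preserves the short elements and the map $i\mapsto2^i$. These determine all symbols of $\mathcal L$, so $\ev$ is an $\mathcal L$-isomorphism. Thus $M$ expands to a model of $\BTC$. In the expansion, a function symbol $F$ denotes
\[
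\vec x\ \mapsto\ \ev F(X_{x_1},\ldots,X_{x_k}).
\]
By Lemma~\ref{embed}(a), this is given by an $\mathcal L$-term $t_F$ that does not depend on $M$.

Conversely, suppose $M$ consists of the binary numerals of a model $\mathfrak N$ of $\VTC$. By Fact~\ref{factA}, $M$ satisfies $\SA$, and $L$ is a copy of the number sort of $\mathfrak N$. Every explicit set $X$ belongs to $\mathfrak N$ by comprehension, and $\ev X=X$ by induction on its digits. Since $\ev$ is onto, $\mathfrak M=\mathfrak N$. So $F=t_F$ holds in every model of $\BTC$, and $\BTC$ is the extension of $\SA$ by these definitions.

Finally, the characteristic function of a sharply bounded formula is a $\TC$ function $F$. The formula is therefore equivalent to $t_F=1$.
\end{proof}

\section{The strength of the systems with division}\label{division}

We shall twice use the following standard derivation of minimization from induction. Suppose $\theta(c)$ holds and $\theta$ has no least witness. Then the formula
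\begin{equation}\label{rev}
\exists j\le c\ \bigl(\theta(j)\wedge(j+t\le c\vee j=0)\bigr)
\end{equation}
holds for $t=0$ and passes from $t$ to $t+1$. For $t\ge c$ it gives $\theta(0)$, a contradiction.

\begin{proof}[Proof of Theorem~\ref{table}]
(a) This follows from Theorem~\ref{qe} and Fact~\ref{factB}.

(b) Length induction for $E_1(\mathcal L)$-formulas, applied to (\ref{rev}) with $\theta$ open and $c$ short, proves short minimization. So both systems contain $\SA$. By Theorem~\ref{qe}, the formulas of Fact~\ref{factB} are, up to equivalence in $\SA$, exactly the $E_n(\mathcal L)$-formulas.

(c) By (b) and (\ref{rev}), $T^1_2$ proves the least number principle for open formulas. Conversely, assume this principle. It includes short minimization, so Lemma~\ref{power}(a) and its proof are available. Let $\theta(x)$ be an $E_1(\mathcal L)$-formula with $k$ quantified variables, and suppose $\theta(0)$ and $\neg\theta(a)$. Choose $b$ exceeding the bounds on these variables for all $x\le a$. Code $t\le a$ together with witnesses $\vec y$ for $\theta(a-t)$ by the number
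\[
tb^k+y_1b^{k-1}+\cdots+y_k .
\]
Being such a code is an open property, and some code exists. The least code gives the least $t$ with $\theta(a-t)$. Then $t>0$, and $\theta(a-t+1)$ fails. This proves induction for $\theta$, so (b) applies.
\end{proof}

\section{Taking care of exponentiation}\label{pell}

In this section $M$ is a model of $\IE_1+\Omega$, in the language of rings. Open induction gives division with remainder. By (\ref{rev}), the least number principle holds for $E_1$-formulas.

\begin{lemma}\label{exp}
$M$ has a definable expansion to a model of $\ALG$ with the following property. For each $c\in M$, the graphs of the new functions, restricted to arguments and values at most $c$, are $E_1$-definable with parameters.
\end{lemma}

\begin{idea}
Along successive Pell pairs, the index increases by one and the value doubles, until the value reaches $a$. So these pairs form a table of the powers of $2$ below $a$. The last pair of the table is used as a parameter.
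\end{idea}

\begin{proof}
Fix $a\ge2$, and let $(u,v)$ be a Pell pair for $a$. If $u=0$, then $v=1$. If $u>0$, put $u^-=(a+2)u-v$. Then $u^-v=u^2-1$, so $0\le u^-<u$, and $(u^-,u)$ is a Pell pair. We call it the predecessor of $(u,v)$, and note that it determines $(u,v)$. The defining equation, viewed as an equation for $v$, has $u^-$ as its other root. So $u$ determines $v$, and $v\le(a+2)u+1$. Quotients and remainders are likewise unique and bounded. Hence open statements about a pair, its predecessor, and their indices and values can be written as $E_1$-formulas in $u$, and so can their negations.

Let $u_a$ be the least first component of a Pell pair of value at least $a$. Let $k_a$ be the index of that pair. Call a pair \emph{low} if $u\le u_a$.

\textbf{Claim.} For each low pair, $v\equiv u+1\pmod a$, and the index is less than the value. If $u>0$, the index is one more than that of the predecessor, and the value is twice that of the predecessor.

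Consider a counterexample with least $u$. The pair $(0,1)$ has index $0$ and value $1$, so $u>0$. The predecessor has index $k$ and value $y$, where $k<y<a$, and $u\equiv u^-+1\pmod a$. Hence $(u,v)$ has index $k+1$, and $v\equiv2u-u^-\equiv u+1\pmod a$. Moreover
\[
v-au=2u-u^-\equiv2(u-au^-)\pmod{2a-1}.
\]
Since $2y\le2a-2$, the value is $2y$, which exceeds $k+1$. This proves the claim.

Distinct low pairs have distinct indices. Indeed, only $(0,1)$ has index $0$, and a least counterexample would yield a smaller one on passing to predecessors. Every $k\le k_a$ is the index of a low pair, by downward $E_1$-induction. Let $f_a(k)$ be the value of that pair. The graph of $f_a$ is $E_1$ in the parameters $a,u_a$, and
\[
f_a(0)=1,\qquad f_a(k+1)=2f_a(k)\ \text{ and }\ f_a(k)<a\quad(k<k_a),\qquad f_a(k_a)\ge a .
\]
By $E_1$-induction each $f_a$ is increasing, and any two agree where both are defined. Their union is an unbounded increasing function $k\mapsto2^k$ on an initial segment $L$. If $2^k<a$, then $k<k_a$.

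For $i,j\in L$, take $a>2^i2^j$. Induction on $t\le j$ gives $i+t\le k_a$ and $f_a(i+t)=f_a(i)f_a(t)$. So $L$ is closed under addition, and $2^{i+j}=2^i2^j$.

For $0<i\in L$, take $a=2^i$, so that $k_a=i$. Let $v_t$ be the second component of the low pair of index $t$. The predecessor formula gives $v_{t+1}\ge av_t$. Also $v_0=1$, and every $v_t$ is below $b=(a+2)u_a+2$. By $E_1$-induction on $t\le i$, we have $it\le k_b$ and $f_b(it)\le v_t$. For the step, $it+i\in L$ and $2^{it+i}\le av_t\le v_{t+1}<b$. Thus $i^2\in L$, and $L$ is closed under multiplication.

Define $\lh y$ as the least $k$ with $y<2^k$; it exists by minimization applied to $f_{y+2}$. Define $e$, $\#$, $\monus$ and division by their intended meanings. The axioms of $\ALG$ follow. On arguments and values at most $c$, all these graphs are $E_1$-definable from the graph of $f_{2c+2}$. For example, if $y>0$, then $\lh y=k$ if and only if $k\le k_{2c+2}$ and $y<f_{2c+2}(k)\le2y$.
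\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ be a model of $\IE_n+\Omega$, expanded as in Lemma~\ref{exp}. Let $\theta(x)$ be an $E_n(\mathcal L)$-formula with parameters, and let $c_0\in M$. Terms are majorized by monotone terms. So some $c\in M$ bounds all quantified variables and all values of subterms of $\theta(x)$, for $x\le c_0$. Replace each quantifier bound by $c$, moving the original bound into the open part.

Now introduce variables, bounded by a parameter, for the values of the subterms. The statement that they have the correct values is $E_1$, by Lemma~\ref{exp}. If the last quantifier block of $\theta$ is existential, say that some correct values satisfy the open part. If it is universal, say that all correct values do. In either case the new quantifiers join the last block. Thus, for $x\le c_0$, $\theta(x)$ is equivalent to an $E_n$-formula of the ring language with parameters. So $M$ satisfies induction for $\theta$, and it is a model of $T^n_2$ by Theorem~\ref{table}(b).

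Conversely, $T^n_2$ contains $\IE_n$. To prove $\Omega$ in it, start from $(0,1)$ and apply the map $(u,v)\mapsto(v,(a+2)v-u)$ exactly $k=\lh(a-1)$ times. This is a polynomial time computation. By induction, the $j$th pair is a Pell pair with $v-au\equiv2^j\pmod{2a-1}$. Since $a\le2^k\le2a-2$, the last pair has value at least $a$. Finally, induction shows that each $f_a$ agrees with the exponentiation of $T^n_2$. So the definitions in Lemma~\ref{exp} recover the original functions.
\end{proof}

\section{On the strength of Diophantine induction}

\begin{corollary}\label{cor1}
$\IE_1+\Omega$ contains $\PV$ and $S^1_2$. Each $\IE_n+\Omega$, for $n\ge1$, is finitely axiomatizable. Over $I\Delta_0$, the axioms $\Omega$ and $\Omega_1$ are equivalent.
\end{corollary}

\begin{proof}
It is known that $\PV\subseteq S^1_2\subseteq T^1_2$, that each $T^n_2$ with $n\ge1$ is finitely axiomatizable, and that $\bigcup_nT^n_2$ is conservative over $I\Delta_0+\Omega_1$; see \cite{Buss} and \cite[Ch.~V]{HP}. Apply Theorem~\ref{main}.
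\end{proof}

So there is a finite list of polynomial equations whose induction axioms, together with $\mathit{PA}^-$ and $\Omega$, imply induction for every NP predicate. The next consequence concerns the original hierarchy, with no growth axiom.

\begin{corollary}
If $\IE_n=\IE_{n+1}$ for some $n\ge1$, then $\Sigma^p_{n+1}\subseteq\Delta^p_{n+1}/\mathrm{poly}$, and the polynomial hierarchy collapses.
\end{corollary}

\begin{proof}
Adding $\Omega$ to both sides gives $T^n_2=T^{n+1}_2$, and hence $T^n_2=S^{n+1}_2$. Kraj\'\i\v cek, Pudl\'ak and Takeuti \cite{KPT} proved that this equality has the stated consequence.
\end{proof}

Lastly, we record soundness and extensional completeness for polynomial time. Both the specifications and the induction formulas are quantifier-free.

\begin{corollary}
Let $\mathbf T$ be $\SA$ with induction for open formulas.
\begin{enumerate}
\item[(a)] If $\varphi$ is open and $\mathbf T\vdash\forall x\exists\vec y\,\varphi$, then some polynomial time algorithm finds suitable $\vec y$ from $x$.
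\item[(b)] For every polynomial time function $f$ there is an open $\mathcal L$-formula $\varphi(x,y,z)$ such that $\mathbf T\vdash\forall x\exists y\exists z\,\varphi$, and $\varphi$ implies $y=f(x)$ in the standard model.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{table}, $\mathbf T=\PV$. Part (a) is Herbrand's theorem for this universal theory. For (b), take the sharply bounded formula saying that $z$ is the computation of a clocked machine for $f$, with input $x$ and output $y$. The theory $\PV$ proves that such $y,z$ exist, and Theorem~\ref{qe} makes the formula open.
\end{proof}

\section{What belongs to earlier work}\label{credit}

Open induction in the language of rings is very weak: Shepherdson \cite{She} showed that it does not prove the irrationality of $\sqrt2$. Wilmers \cite{Wil} showed that $\IE_1$ has no recursive nonstandard model. The closest predecessor of Theorem~\ref{main} is Kaye's theorem \cite{Kaye} that $\IE_1$, with a Diophantine axiom of exponential growth, is $I\Delta_0+\exp$. His argument formalizes the Matiyasevich--Robinson--Davis--Putnam theorem, whose classical proofs use numbers of exponential length. Section~\ref{pell} follows him, and ultimately J.~Robinson \cite{Rob}, in using Pell equations. We know of no earlier proof that $\IE_1$, with a growth axiom of the strength of $\Omega_1$, contains even $\PV$.

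Je\v r\'abek \cite{Jer06} proved that induction for sharply bounded formulas gives $\PV$ when $\lfloor x/2^i\rfloor$ is in the language. Boughattas and Ko\l odziejczyk \cite{BK} proved that it is very weak without this function. Theorem~\ref{table}(a) removes the sharply bounded quantifiers from Je\v r\'abek's result, at the price of general division and short minimization. Our proof depends on his formalization \cite{Jer22} of the algorithms of Hesse, Allender and Barrington \cite{HAB}, from which the use of Chinese remaindering also comes.

In the standard model, Mazzanti \cite{Maz} generated the Kalm\'ar elementary functions by composition from arithmetical operations. Volkov \cite{Vol} generated the $\TC$ functions from such operations together with bitwise conjunction. Read in the standard model, Theorem~\ref{qe} dispenses with conjunction. Combined with the Diophantine definition of exponentiation in \cite{AM}, it also implies the equality $\mathrm D=\mathrm{NP}$ proposed by Adleman and Manders. According to \cite[Appendix~D]{Pre}, recent preprints by Yu and Ganz make claims that include this equality. We know those preprints only through that report and do not use them. We claim no priority for statements about the standard model. The contribution of this paper is the identification of the theories.

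Several ingredients are classical. Reading coefficients off an integer is Kronecker's substitution, used for binomial coefficients in \cite{Rob}. Formulas like the one in Lemma~\ref{power}(b) are familiar from the work on arithmetic terms. Lemma~\ref{clos} is an arithmetized version of the closure properties of multiple binomial sums \cite{BLS}. The numbers $4^{j+r}s(j,r)$ are the super Catalan numbers \cite{Ges}. The concentration argument in Theorem~\ref{had} is modelled on Bernstein polynomials. Lemma~\ref{primes} is Nair's argument \cite{Nair}. The polynomial in Lemma~\ref{res} is a modulus-amplifying polynomial of the kind used by Toda, Yao, and Beigel and Tarui \cite{BT}.

\section{Questions for the future}

We have not shown that short minimization can be dropped from Theorem~\ref{table}(a). Does $\ALG$ with ordinary open induction already give $\PV$? The first obstacle is Lemma~\ref{conv}, where a statement at stage $m+1$ depends on several statements at stage $m$. Japaridze \cite{Jap} meets a similar difficulty when he passes from his weak induction rule to his full one. We do not know whether ordinary open induction proves (\ref{nocarry}) even for $F=1+U$.

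Our terms increase lengths polynomially, which is why $\Omega$ is needed. It would be interesting to know how small the increase can be made. A linear bound, for a suitable class of predicates, would be the first step towards describing $\IE_n$ itself as a theory of linear time.

Finally, nothing here separates Buss's theories unconditionally. Theorem~\ref{main} does restate that problem in purely algebraic terms. The hierarchy $T^n_2$ differs from its first level exactly if some discretely ordered ring satisfies $\Omega$ and induction for the formulas (\ref{dio}), but fails bounded induction.

\end{document}
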